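# Critical lattices and densest packings of $L_p$-balls in all dimensions, for large $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minkowski's problem asks for the critical lattices of the unit ball of the $L_p$-norm. Its solution in the plane underlies the classification of $L_p$-Dirichlet improvable numbers. We solve the problem in every dimension $n$ for $p\ge C(n\log n)^3$. The critical determinant is $2^{-n/p}(1+n\varsigma)$, where $(1+\varsigma)^p+(n-1)\varsigma^p=2$, and the critical lattice is unique up to changes of signs of the coordinates.

For $p$ sufficiently large in terms of $n$, we show that this lattice is optimal among *all* packings by congruent copies of the ball, with arbitrary rotations allowed. For $n=3$ this proves a conjecture of Jiao, Stillinger and Torquato for all large $p$. We also obtain the sharp constant in the $L_p$ version of Dirichlet's theorem for systems of linear forms. No computer calculations are used.

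## 1. Introduction

### 1.1. Classical background

Let $\mathcal B_p^n=\{x\in\mathbb R^n:\|x\|_p\le1\}$. A lattice is *admissible* if it has no non-zero point in the interior of $\mathcal B_p^n$. The least determinant of an admissible lattice is the *critical determinant* $\Delta(\mathcal B_p^n)$, and the lattices attaining it are *critical*. They give the densest lattice packings of $\frac12\mathcal B_p^n$. For the cube they were found by Hajós [10].

**Theorem A.** *One has $\Delta(\mathcal B_\infty^n)=1$. Up to a permutation of the coordinates, the critical lattices are those with a unipotent triangular basis.*

For finite $p$, even the planar problem took eighty years. Davis [5] found that the answer changes at a certain $p_0\approx2.57$. Malyshev and Voronetsky [14] treated $p\ge6$ by hand, and Glazunov, Golovanov and Malyshev [9] completed the solution by computer. Moshchevitin and Shulga [16] found flaws in those computations and carried them out anew. For large $p$ the result is as follows.

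**Theorem B.** *Let $p>p_0$, and let $\varsigma>0$ satisfy $(1+\varsigma)^p+\varsigma^p=2$. Then $\Delta(\mathcal B_p^2)=2^{-2/p}(1+2\varsigma)$, and there are exactly two critical lattices.*

Critical lattices govern Dirichlet improvability with respect to a norm [1, 13]. In [16], the planar solution leads to a description of all $L_p$-Dirichlet improvable real numbers.

### 1.2. Higher dimensions

For vectors and matrices, even the constant in the $L_p$ version of Dirichlet's theorem requires an answer to the following question.

**Problem I.** *What are the critical lattices of $\mathcal B_p^n$ for $n\ge3$?*

The answer is known for the cube, for the octahedron in $\mathbb R^3$ [15], and for Euclidean balls in finitely many dimensions. We know of no earlier solution with $n\ge3$ and $p\notin\{1,2,\infty\}$.

In the plane, no packing by congruent copies of a centrally symmetric convex body is denser than the best lattice packing [8]. In higher dimensions this fails in general, so there is a second and harder question.

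**Problem II.** *What is the densest packing of $\mathbb R^n$ by congruent copies of $\mathcal B_p^n$?*

For $p=2$ this is the sphere packing problem, solved for $n=3,8,24$ in [11, 19, 3]. The answer is known for very few other bodies that do not tile space; see [2]. On the basis of simulations, Jiao, Stillinger and Torquato [12] conjectured that for $n=3$ and $p\ge2.3018\ldots$ the optimum is a lattice which they call $\mathbb C_1$. The restriction of this conjecture to lattice packings is listed as open in [7, §5]. Numerical upper bounds for translative packings were obtained in [6].

We solve both problems for large $p$. Define $\varsigma>0$ by
$$(1+\varsigma)^p+(n-1)\varsigma^p=2 .$$
Let $J$ be the $n\times n$ matrix with all entries $1$, and put
$$B=2^{-1/p}(I+\varsigma J),\qquad \Lambda_{n,p}=B\mathbb Z^n,\qquad D=\det B=2^{-n/p}(1+n\varsigma).$$
Up to scaling and signs, $\Lambda_{2,p}$ is the lattice of Theorem B, and $\Lambda_{3,p}$ is $\mathbb C_1$.

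**Theorem 1.** *For every $n\ge2$ there is $p(n)$ with the following property. If $p\ge p(n)$, then every packing of $\mathbb R^n$ by congruent copies of $\frac12\mathcal B_p^n$ has upper density at most*
$$\frac{2^{n/p}\,\Gamma(1+1/p)^n}{(1+n\varsigma)\,\Gamma(1+n/p)} .$$
*This density is attained by $\Lambda_{n,p}+\frac12\mathcal B_p^n$. Up to isometry, no other periodic packing attains it.*

The proof uses compactness and gives no value of $p(n)$. In particular, we do not reach the whole range conjectured in [12]. For lattices we obtain a polynomial range.

**Theorem 2.** *There is an absolute constant $C$ such that for $n\ge2$ and $p\ge C(n\log n)^3$,*
$$\Delta(\mathcal B_p^n)=2^{-n/p}(1+n\varsigma).$$
*The critical lattices are exactly the $2^{n-1}$ lattices $\operatorname{diag}(\pm1,\dots,\pm1)\Lambda_{n,p}$.*

Some growth of $p$ with $n$ is necessary; see Remark 1.

As $p\to\infty$, dense packings approach cube tilings. These are very flexible, since columns can slide and layers can turn. A perturbation argument around $\mathbb Z^n$ is therefore not enough.

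We circumscribe a unit cube about each body. To leading order, the cubes can overlap only along faces of codimension two at which four of them meet, and the overlap has cross-section at most $(\log2)^2/p^2$. This singles out one tiling and one deformation of it. We then pass from the asymptotic bound to an exact one by making the defects of a packing pay for all error terms. The division into defects and a nearly crystalline part is familiar from Theil's work [18].

### 1.3. Structure of the paper

Section 2 contains three elementary lemmas, and Section 3 the Diophantine corollaries. Section 4 proves the asymptotic form of Theorem 1, and Section 5 makes it exact. Section 6 proves Theorem 2, independently of Sections 4 and 5.

## 2. Auxiliary remarks

Throughout,
$$\varepsilon=1/p,\qquad \kappa=\log2,\qquad K=\tfrac12\mathcal B_p^n,\qquad Q=[-\tfrac12,\tfrac12]^n .$$
A *ridge* of a cube is a face of dimension $n-2$. Zero-dimensional volume means counting measure.

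We have $\varsigma\le2^\varepsilon-1\le\varepsilon$ and $B_{11}-B_{12}=2^{-\varepsilon}$, and the columns of $B$ have $p$-norm $1$. Hence, for $p\ge10n$ and with absolute constants,
$$1-n\varepsilon^p\le B_{11}\le1,\qquad B_{12}=\kappa\varepsilon+O(\varepsilon^2),\qquad D=1-\tbinom n2\kappa^2\varepsilon^2+O(n^3\varepsilon^3).\tag{1}$$
The last formula follows by expanding $\operatorname{tr}\log B$. Also $D\le1$, because $B$ is positive definite with trace at most $n$.

**Lemma 1.** *The lattice $\Lambda_{n,p}$ is admissible, and $\|Be_i\|_p=\|B(e_i-e_j)\|_p=1$ for $i\ne j$.*

*Proof.* Let $v\in\mathbb Z^n\setminus\{0\}$ have coordinate sum $\Sigma\ge0$. Then $2\|Bv\|_p^p=\sum_i|v_i+\varsigma\Sigma|^p$. If $\Sigma=0$, at least two coordinates of $v$ are non-zero. If $\Sigma>0$, then either $v=e_i$ or the positive coordinates of $v$ add up to at least $2$. In each case the sum is at least $2$. It equals $2$ for $v=e_i$ and $v=e_i-e_j$. ∎

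**Lemma 2.** *If $X,Y\ge0$ and $e^{-X}+e^{-Y}\ge1$, then $XY\le\kappa^2$. If $XY\to\kappa^2$ along a sequence of such pairs, then $X,Y\to\kappa$.*

*Proof.* We may assume $X>0$. With $t=e^{-X}$ we have $XY\le f(t):=\log t\,\log(1-t)$. The function
$$t(1-t)f'(t)=(1-t)\log(1-t)-t\log t$$
is strictly concave on $[0,\frac12]$ and vanishes at both ends. So $f$ is strictly increasing on $(0,\frac12]$. Since $f(t)=f(1-t)$, both claims follow. ∎

**Lemma 3.** *Let $\chi_{ij}=\chi_{ji}=\pm1$ for $i\ne j$. Then either $\chi_{ij}=\chi_i\chi_j$ for some signs $\chi_1,\dots,\chi_n$, or there is $v\in\{0,\pm1\}^n$ with three non-zero entries such that*
$$x_i=v_i+\kappa\varepsilon\sum_{j\ne i}\chi_{ij}v_j+o(\varepsilon)\ \ \text{for all } i\quad\Longrightarrow\quad\|x\|_p^p=\tfrac34+o(1)$$
*as $p\to\infty$ with $p\ge n$.*

*Proof.* Put $\chi_1=1$ and $\chi_i=\chi_{1i}$. If $\chi_{ij}=-\chi_i\chi_j$ for some $i\ne j$, take $v=e_1-\chi_ie_i-\chi_je_j$. Three coordinates of $x$ then have absolute value $1-2\kappa\varepsilon+o(\varepsilon)$, and the others are $O(\varepsilon)$. ∎

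## 3. Corollaries of the main results

The first corollary is the classical reformulation of Theorem 2.

**Corollary 1.** *Let $p\ge C(n\log n)^3$. For any $n$ real linear forms $L_1,\dots,L_n$ in $n$ variables with determinant $1$, there is $x\in\mathbb Z^n\setminus\{0\}$ with*
$$|L_1(x)|^p+\dots+|L_n(x)|^p\le2(1+n\varsigma)^{-p/n}.$$
*The constant is best possible.*

For a real $n_1\times n_2$ matrix $\Theta$, where $n_1+n_2=n$, put
$$\Lambda_\Theta(t)=\begin{pmatrix}t^{1/n_1}I&0\\0&t^{-1/n_2}I\end{pmatrix}\begin{pmatrix}I&\Theta\\0&I\end{pmatrix}\mathbb Z^n,\qquad d^{[p]}(\Theta)=\limsup_{t\to\infty}\ \min_{0\ne z\in\Lambda_\Theta(t)}\|z\|_p .$$
The matrix is *$p$-Dirichlet improvable*, written $\Theta\in\mathbf{DI}_p$, if $d^{[p]}(\Theta)<\Delta(\mathcal B_p^n)^{-1/n}$. Let $\mathbf{BA}$ be the set of badly approximable matrices.

**Corollary 2.** *Let $p\ge C(n\log n)^3$.*

**(a)** *For every $\Theta$ we have $d^{[p]}(\Theta)\le2^{1/p}(1+n\varsigma)^{-1/n}$, with equality for almost every $\Theta$.*

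**(b)** *$\Theta\notin\mathbf{DI}_p$ if and only if one of the lattices $D^{-1/n}\operatorname{diag}(\pm1,\dots,\pm1)\Lambda_{n,p}$ is a limit point of $\Lambda_\Theta(t)$ as $t\to\infty$.*

**(c)** *If $n\ge3$, then $\mathbf{BA}\subset\mathbf{DI}_p$. In particular, $\mathbf{DI}_p$ has full Hausdorff dimension.*

*Proof.* For every norm, the Dirichlet improvable matrices form a null set [13, Theorem 1.4]. Together with Theorem 2 this gives (a). Part (b) follows from Theorem 2 and Mahler's compactness criterion.

For (c) we use the argument of [13, §4]. If $\Theta\in\mathbf{BA}$, its trajectory is bounded [4], so its limit points form a compact set invariant under the flow. Since $n\ge3$, two indices $i,j$ lie in the same diagonal block. Each lattice in (b) contains a non-zero multiple of $e_i+e_j$ or $e_i-e_j$, so its full orbit is unbounded. Hence it is not a limit point. Finally, $\mathbf{BA}$ has full dimension [17]. ∎

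For $n=2$, the inclusion in (c) fails whenever $\varsigma$ is badly approximable [16].

**Remark 1.** The formula of Theorem 2 is false for $1\le p\le n/\log_2(4n+2)$. Consider the vectors $v\in\mathbb Z^n$ with
$$\sum v_i\equiv0\pmod2,\qquad \sum iv_i\equiv0\pmod{2n+1}.$$
They form a lattice of index at most $4n+2$, whose non-zero vectors satisfy $\|v\|_p^p\ge\|v\|_1\ge4$. Thus $\Delta(\mathcal B_p^n)\le(4n+2)4^{-n/p}\le2^{-n/p}<D$.

## 4. Application of a compactness argument

In Sections 4 and 5 the dimension is fixed, and $o(1)$ refers to $p\to\infty$.

### 4.1. Local energy

Consider a packing by bodies $K_\alpha=x_\alpha+R_\alpha K$, where $R_\alpha\in O(n)$. Call it *saturated* if every point of $\mathbb R^n$ is within distance $\sqrt n$ of a centre $x_\alpha$. Put
$$Q_\alpha=x_\alpha+R_\alpha Q,\qquad m=\sum_\alpha\mathbf 1_{Q_\alpha}.$$
Let $\sigma_\alpha$ be the $(n-2)$-dimensional volume on the ridges of $Q_\alpha$. Its mass is $4\binom n2$. Define the signed measure
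$$\mu=p^2(1-m)\,dy+c_p\sum_\alpha\sigma_\alpha,\qquad c_p=\frac{p^2(1-D)}{4\binom n2}.$$
By (1), $c_p\to\kappa^2/4$.

Fix a smooth radial function $\phi\ge0$ which is positive exactly on $\{|y|<20n\}$. For a saturated packing put
$$\psi_\alpha(y)=\frac{\phi(y-x_\alpha)}{\sum_\beta\phi(y-x_\beta)},\qquad E_\alpha=\int\psi_\alpha\,d\mu .$$
If the packing is periodic, with $N$ bodies in a period cell of volume $V$, then summation over one period gives
$$\sum_\alpha E_\alpha=p^2(V-ND).\tag2$$
In particular, $E_\alpha=0$ for every body of $\Lambda_{n,p}+K$.

### 4.2. Charts

Put $M=50n$. A *chart* at $\alpha$ labels some bodies by the points $k\in\mathbb Z^n$ with $\|k\|_\infty\le M$, and gives $\alpha$ the label $0$. It also includes a choice of the matrices $R_k$, which the bodies determine only up to signed permutations. We require each $R_k^{-1}R_{k+e_i}$ to be close to $I$.

For an *edge* $f=(k,k+e_i)$, define a skew matrix $\Omega_f$ near $0$ and a vector $z_f$ by
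$$R_k^{-1}R_{k+e_i}=e^{\Omega_f},\qquad z_f=e^{-\Omega_f/2}R_k^{-1}(x_{k+e_i}-x_k).$$
We identify $f$ with the common facet of the grid cubes $k+Q$ and $k+e_i+Q$, and measure $y\perp e_i$ from its centre. The rescaled *gap* and *slips* are the affine functions
$$H_f(y)=p^2\,(z_f-Be_i+\Omega_fy)_i,\qquad S_f^j(y)=p\,(z_f-Be_i+\Omega_fy)_j\quad(j\ne i).$$
Let $\xi_f$ be the vector of all their coefficients, and let $\xi=(\xi_f)_f$. Thus $\xi=0$ means that the labelled bodies are placed exactly as in $\Lambda_{n,p}+K$.

**Proposition 1.** *Let $p\to\infty$ along a sequence, and for each $p$ let $\alpha$ be a body of a saturated packing.*

**(a)** *We have $\liminf E_\alpha\ge0$.*

**(b)** *Suppose that $E_\beta\le o(1)$ for all $\beta$ with $|x_\beta-x_\alpha|\le Mn$. Then, along a subsequence, there are charts at $\alpha$ with $\xi\to0$.*

### 4.3. Proof of Proposition 1

Normalize $x_\alpha=0$ and $R_\alpha=I$. We pass to subsequences freely, and we may assume $E_\alpha\le1$. The cubes converge locally to non-overlapping *limit cubes*, and $\psi_\alpha$ converges uniformly to a function which is positive on $W=\{|y|<20n\}$. Let $\sigma$ be the weak limit of $\sum\sigma_\beta$.

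**Step 1. Overlaps concentrate on ridges.** Almost everywhere,
$$(m-1)_+\le\sum_\beta\mathbf 1_{Q_\beta\setminus K_\beta}.$$
Let $y\in Q\setminus K$, and let $u\ge v$ be the two largest of the numbers $2|y_i|$. Then $u^p+(n-1)v^p>1$ and $u^p\ge1/n$, so
$$1-u\le\varepsilon(u^{-p}-1)\le n^2\varepsilon v^p .$$
The corresponding subset of the $(u,v)$-square has area at most $n^2\varepsilon^2$. For fixed $\delta>0$, its part with $v\le1-\delta$ has exponentially small area. Hence $p^2(m-1)_+dy$ converges weakly to a measure $\nu$, which is bounded by a constant multiple of $\sigma$.

Since $E_\alpha\le1$, the uncovered set $\{m=0\}$ now has volume $O(\varepsilon^2)$ in each compact subset of $W$. So the limit cubes cover $W$, and $p^2\mathbf 1_{\{m=0\}}dy$ converges on $W$ to a measure $\nu_0\ge0$. The limit of $\mu$ on $W$ is
$$\mu_\infty=\nu_0+\left(\tfrac14\kappa^2\sigma-\nu\right).\tag3$$

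**Step 2. Adjacent facets.** Suppose that facets of two limit cubes share a relatively open set $G\subset W$. Shrink $G$ so that it stays away from all ridges. The signed gap between the two approximating facet hyperplanes is an affine function $g$ on $G$.

Near $G$ the bodies differ from their cubes by an exponentially small amount, so $g\ge-o(\varepsilon^2)$. Moreover, $\int_Gg_+$ is at most the uncovered volume near $G$. Thus $\int_G|g|=O(\varepsilon^2)$. As $g$ is affine, *the two hyperplanes agree up to $O(\varepsilon^2)$ on bounded sets*. If $\nu_0=0$, they agree up to $o(\varepsilon^2)$.

**Step 3. Ridges.** Take a point of $W$ on a ridge with affine hull $L$. After discarding a $\sigma$-null set of points, every face of a limit cube through this point has an affine hull containing $L$. Near the point, the tiling is therefore the product of $L$ and a tiling of the plane by quadrants and half-planes. There are either two quadrants and a half-plane (a *T-point*), or four quadrants (a *cross point*).

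Near the point, $\nu$ is carried by $L$. By Step 2, two cubes which are adjacent along a facet overlap only in a slab of thickness $O(\varepsilon^2)$. Such a slab contributes no mass to $L$ in the limit. In particular, $\nu=0$ near a T-point.

At a cross point, number the cubes cyclically and use orthonormal coordinates $(y_1,y_2,w)$ attached to $Q_1$. Apply Step 2 to the four adjacent pairs, and use that the two relevant facets of $Q_2$ are perpendicular, as are those of $Q_4$. Up to displacements $O(\varepsilon^2)$ of their sides, the sections of the cubes at fixed $w$ are then locally
$$\begin{aligned}Q_1&:\ y_1\ge0,\ y_2\ge0,& Q_2&:\ y_1\le0,\ y_2\ge-\varepsilon Y,\\ Q_3&:\ y_1\le-\varepsilon X,\ y_2\le-\varepsilon Y,\quad& Q_4&:\ y_1\ge-\varepsilon X,\ y_2\le0.\end{aligned}\tag4$$
Here $X,Y$ are affine functions of $w$, and $\varepsilon X,\varepsilon Y\to0$. The sections of $Q_1\cap Q_3$ and $Q_2\cap Q_4$ have total area
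$$\varepsilon^2\big((XY)_++o(1)\big).$$

Suppose $XY>0$. Then one diagonal pair overlaps in a rectangle with sides $\varepsilon|X|$ and $\varepsilon|Y|$. In both cubes, the centre of this rectangle lies at depth at least $\varepsilon X'/2$ and $\varepsilon Y'/2$ below the two relevant facets, where
$$X'=(1-o(1))|X|-O(\varepsilon),\qquad Y'=(1-o(1))|Y|-O(\varepsilon).$$
It stays away from all other facets, and it cannot be interior to both bodies. Hence $e^{-X'}+e^{-Y'}\ge1$, once an exponentially small term is absorbed into the errors $O(\varepsilon)$. If $X'$ or $Y'$ is negative, then $XY=o(1)$. Otherwise Lemma 2 applies. In all cases, uniformly in $w$ near the point,
$$XY\le\kappa^2+o(1).\tag5$$

Near a cross point, $\sigma$ is four times the volume on $L$. So the bracket in (3) is a non-negative measure, and it is non-zero near every T-point. By Step 1 and lower semicontinuity,
$$\liminf E_\alpha\ge\int_W(\lim\psi_\alpha)\,d\mu_\infty\ge0 .$$
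This proves (a).

**Step 4. The case of equality.** Assume the hypothesis of (b), and apply Steps 1–3 to every $\beta$ occurring in it. By saturation, the corresponding balls cover $\{|y|<(M+10)n\}$. On this set both terms of (3) vanish. In particular $\nu_0=0$, and there are no T-points.

If two facets share a relatively open set but are not equal, then a ridge of one crosses the relative interior of the other. This produces T-points. Hence the tiling is facet-to-facet, and it contains the cubes $k+Q$ with $\|k\|_\infty\le M+3$. We label the bodies accordingly and choose $R_k\to I$.

Near a cross point, equality in (3) and the bound (5) give $XY\to\kappa^2$ in measure. By Lemma 2, $|X|$ and $|Y|$ tend to $\kappa$ in measure. Being affine, $X$ and $Y$ converge along a subsequence to the same constant $\pm\kappa$. Combining this with Step 2, for every edge $f$ of direction $i$ we get
$$\Omega_f=o(\varepsilon),\quad \Omega_fe_i=o(\varepsilon^2),\quad (z_f)_i=1+o(\varepsilon^2),\quad (z_f)_j=\pm\kappa\varepsilon+o(\varepsilon)\ \ (j\ne i).\tag6$$
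By (4), the sign is the same for the four edges around a ridge.

Thus $R_k=I+o(\varepsilon)$, and the limit $u(k)=\lim(x_k-k)/(\kappa\varepsilon)$ exists. Its forward differences satisfy
$$\partial_iu_i=0,\qquad\partial_iu_j=\partial_ju_i=:\chi_{ij}\in\{\pm1\}\quad(i\ne j).$$
It follows that $\partial_i\chi_{ij}=\partial_j\chi_{ij}=0$. For $l\ne i,j$ we obtain $\partial_l^2\chi_{ij}=\partial_i\partial_l\chi_{lj}=0$. An arithmetic progression of three signs is constant, so $\chi_{ij}$ does not depend on $k$.

In the second alternative of Lemma 3, both $\|x_v\|_p^p$ and $\|R_v^{-1}x_v\|_p^p$ tend to $3/4$. Then $x_v/2$ is interior to the bodies labelled $0$ and $v$, which is impossible. So $\chi_{ij}=\chi_i\chi_j$. After reversing some coordinate axes, all signs in (6) are positive. By (1), this means $\xi\to0$. ∎

## 5. Proof of Theorem 1

Fix a small constant $\eta>0$, to be specified in Lemma 5. From now on we use only charts with $|\xi_f|\le\eta$ for all $f$. Up to an isometry, the cubes of such a chart lie within $O(\varepsilon)$ of the grid cubes. They leave no room for other bodies, so they determine $E_\alpha$.

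Let $\mathcal G$ be the group generated by the permutation matrices and $-I$. Two charts sharing an edge differ by a translation of labels and a signed permutation. All coordinates of $z_f$ are positive in both charts, so this signed permutation belongs to $\mathcal G$. Conversely, $\mathcal G$ acts on the charts at $\alpha$. Since it commutes with $B$, it acts on $\xi$ by linear isometries. The element $-I$ exchanges the edges $f$ and $-f$ and replaces $y$ by $-y$ in $H_f$ and $S_f^j$.

A *small term* is a quantity of the form
$$L(\xi)+o(1)|\xi|^2,$$
where $L$ is a linear functional which depends only on $p$ and has norm $o(1)$. All estimates are uniform in the chart. By Taylor's formula, a function which vanishes at $\xi=0$ and tends to $0$ in $C^2$ is a small term.

### 5.1. Expansion of the energy

Let $\rho$ be the grid ridge surrounded by the cubes labelled $k$, $k+e_i$, $k+e_j$ and $k+e_i+e_j$. It has two *corners*: the pair of edges at $k$, and the pair at $k+e_i+e_j$. For a corner $c=(f,f')$ with directions $i,j$, write $\rho(c)=\rho$ and define on $\rho$ the function
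$$q_c=\kappa^2-(\kappa+S_f^j)(\kappa+S_{f'}^i).$$
The functions $H_f$ and $q_c$ do not depend on the chart. The inequality $g\ge-o(\varepsilon^2)$ of Step 2 and the inequality (5) give
$$H_f\ge-o(1)\ \text{ on } f,\qquad q_c\ge-o(1)\ \text{ on }\rho(c).\tag7$$
These hold first at interior points, and then uniformly because the coefficients are bounded.

Put $\psi(y)=\phi(y)/\sum_{k\in\mathbb Z^n}\phi(y-k)$.

**Lemma 4.** *In a chart at $\alpha$,*
$$E_\alpha=\sum_f\int_f\psi H_f+\frac12\sum_c\int_{\rho(c)}\psi\,q_c+\mathcal R_\alpha,$$
*where $\mathcal R_\alpha$ is a small term.*

*Proof.* We drop the packing condition and consider the manifold of positions of the labelled cubes near the grid, modulo isometries. On it,
$$\int\psi_\alpha(1-m)\,dy\qquad\text{and}\qquad\sum_k\int\psi_\alpha\,d\sigma_k$$
are smooth functions independent of $p$.

For an edge $f$ of direction $i$, call $(z_f)_i-1$ and the entries of $\Omega_fe_i$ *normal* quantities. Call the remaining entries of $z_f$, and the entries of $\Omega_f$ outside row and column $i$, *tangential*. Together these quantities embed the manifold near the grid.

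Choose a maximal family $\zeta$ of normal quantities with independent differentials at the grid. Complete it by tangential quantities $\zeta'$ to a coordinate system, and put $\zeta=\varepsilon^2Z$ and $\zeta'=\varepsilon Z'$. For bounded $(Z,Z')$, all normal quantities are $O(\varepsilon^2)$ and all tangential ones are $O(\varepsilon)$.

For such positions, $1-m$ is supported within $O(\varepsilon)$ of the grid facets. We split its support into three parts.

* The part within $O(\varepsilon)$ of faces of codimension three has volume $O(\varepsilon^3)$.
* Along a facet $f$, outside an $O(\varepsilon)$-neighbourhood of the ridges, $1-m$ is the signed indicator of a slab of thickness $\varepsilon^2H_f+O(\varepsilon^3)$.
* Near a ridge the sections have the form (4), with $Y=\kappa+S_f^j+o(1)$ and $X=\kappa+S_{f'}^i+o(1)$ for either corner. For the four quadrants in (4),
$$m-1=(\mathbf 1_{y_1\ge-\varepsilon X}-\mathbf 1_{y_1\ge0})(\mathbf 1_{y_2\ge-\varepsilon Y}-\mathbf 1_{y_2\ge0}).$$
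So the integral of $1-m$ over a section of diameter $O(\varepsilon)$ is $-\varepsilon^2XY+O(\varepsilon^3)$.

Since $4c_p\to\kappa^2$, we conclude that $\mathcal R_\alpha\to0$ for each fixed $(Z,Z')$.

A smooth function of $(\varepsilon,Z,Z')$ which is $O(\varepsilon^d)$ remains smooth after division by $\varepsilon^d$. Therefore $\mathcal R_\alpha$ is a smooth function of $(\varepsilon,Z,Z')$ and of the convergent constants $c_p$, $pB_{12}$ and $p^2(B_{11}-1)$. Hence $\mathcal R_\alpha\to0$ in $C^2$ on bounded sets of $(Z,Z')$.

By (2), $\mathcal R_\alpha$ vanishes at the position given by $\Lambda_{n,p}$. The deviations of $(Z,Z')$ from their values at this position are, up to sign, coordinates of $\xi$. So $\mathcal R_\alpha$ is a small term. ∎

### 5.2. The packing constraints

Write $H_f=h+a\cdot y$. For a corner $c=(f,f')$, write
$$S_f^j=s+b\cdot w,\qquad S_{f'}^i=s'+b'\cdot w,\qquad\xi_c=(s,s',b,b'),$$
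where $w\in[-\frac12,\frac12]^{n-2}$ is measured from the centre of $\rho(c)$. Since $\Omega_f$ and $\Omega_{f'}$ are skew, these are all the coefficients of the two slips.

**Lemma 5.** *If $\eta$ is small enough and $p$ is large, there are functions $T_f,T_c$ of $\xi$, non-negative for every packing, such that*
$$T_f=h+O(|\xi|^2)+\text{small},\qquad T_c=-(s+s')+O(|\xi|^2)+\text{small},$$
$$\int_fH_f\ge\tfrac12T_f+\tfrac1{25}(h^2+|a|^2)+\text{small},\qquad\int_{\rho(c)}q_c\ge\tfrac12T_c+\tfrac1{25}|\xi_c|^2+\text{small}.$$

*Proof.* **Facets.** After an isometry, the two bodies are $\pm z_f/2+e^{\pm\Omega_f/2}K$. Take the test point $P=-a+\varepsilon^2te_i$ and put
$$F_\pm=\|e^{\mp\Omega_f/2}(z_f\mp2P)\|_p .$$
As $P$ is not interior to both bodies, $\max(F_+,F_-)\ge1$. All coordinates other than the $i$-th are less than $\frac12$ in absolute value. They contribute exponentially little, together with two derivatives. Thus
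$$p^2(F_\pm-1)\longrightarrow h-|a|^2\mp2t$$
in $C^2$, as functions of $(\xi_f,t)$.

By the implicit function theorem, $F_+=F_-$ for some $t=t(\xi_f)$ which tends to $0$ in $C^2$. Let $T_f\ge0$ be the common value of $p^2(F_\pm-1)$. At $\xi=0$ we have $t=0$, and $T_f=0$ by Lemma 1. Hence
$$T_f=h-|a|^2+\text{small}.$$
Now $\int_fH_f=h$, and $h^2\le2T_f^2+2|a|^4+\text{small}$. Since $T_f,|a|=O(\eta)$, the first inequality follows.

**Corners.** Using $-I$, we may assume that $c$ is the corner at $k$. Normalize $x_k=0$ and $R_k=I$. Let $x,x'$ be the centres of the bodies $k+e_i$ and $k+e_j$. With $w=b+b'$, take
$$P=\tfrac12(x+x')+w+\tfrac12\varepsilon t(e_i-e_j),$$
$$F=\|2e^{-\Omega_f}(x-P)\|_p^p,\qquad F'=\|2e^{-\Omega_{f'}}(x'-P)\|_p^p .$$
Again $\max(F,F')\ge1$. Up to $O(\varepsilon^2)$, the $i$-th and $j$-th coordinates of the vector defining $F$ have absolute values
$$1-\varepsilon(\kappa+s'+t)\qquad\text{and}\qquad1-\varepsilon(\kappa+s+2b\cdot w+t).$$
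The other coordinates are less than $\frac12$ in absolute value. The same computation applies to $F'$. Therefore, in $C^2$,
$$F\to\tfrac12e^{-t}\big(e^{-s'}+e^{-s-2b\cdot w}\big),\qquad F'\to\tfrac12e^{t}\big(e^{-s}+e^{-s'-2b'\cdot w}\big).$$

Choose $t$ so that $F=F'$, and put $T_c=\log(FF')\ge0$. By Lemma 1, $T_c=0$ at $\xi=0$. So $T_c=G+\text{small}$, where $G$ is the logarithm of the product of the two limits:
$$G=-(s+s')+\tfrac14(s-s')^2-|b+b'|^2+O(|\xi_c|^3).$$
On the other hand,
$$\int_{\rho(c)}q_c=-\kappa(s+s')-ss'-\tfrac1{12}\,b\cdot b' .$$
Up to $O(|\xi_c|^3)$, the expression $\int q_c-\kappa G+G^2$ therefore equals
$$\tfrac34(s+s')^2+\tfrac{1-\kappa}4(s-s')^2+\big(\kappa-\tfrac1{24}\big)|b+b'|^2+\tfrac1{24}\big(|b|^2+|b'|^2\big).$$
This form is at least $\frac1{24}|\xi_c|^2$, because $\kappa=0.693\ldots$. For small $\eta$ we get
$$\int q_c\ge\kappa T_c-T_c^2+\tfrac1{25}|\xi_c|^2+\text{small},\qquad0\le T_c\le\kappa-\tfrac12 .$$
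This proves the second inequality. ∎

### 5.3. Summation

Repeating periodically the bodies contained in a large cube shows that it suffices to bound the density of periodic packings. A periodic packing which is not saturated can be made saturated, and strictly denser, by enlarging its period and adding bodies. Also $\operatorname{vol}K=\Gamma(1+1/p)^n/\Gamma(1+n/p)$. By (2), it remains to prove that a saturated periodic packing has $\sum E_\alpha\ge0$, with equality only for $\Lambda_{n,p}+K$ up to isometry. All sums and counts below are over one period.

**Defects.** By Proposition 1, there is $\theta>0$ such that the following holds for large $p$. Call $\alpha$ *regular* if $E_\beta\le\theta$ whenever $|x_\beta-x_\alpha|\le Mn$. Then every regular body has a chart with $|\xi_f|\le\eta$ for all $f$. Moreover, $E_\alpha\ge-o(1)$ uniformly for all bodies.

Call a regular body *deep* if all bodies in its chart are regular. Let $N_1$ be the number of bodies with $E_\alpha>\theta$. There are $O(N_1)$ bodies which are not deep. Hence
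$$\sum_{\alpha\ \rm not\ regular}E_\alpha\ge(\theta-o(1))N_1.\tag8$$

**Regular bodies.** Sum the formula of Lemma 4 over the regular bodies. Every facet and ridge receives a bounded non-negative weight. On the facets and ridges of a deep body this weight is $\sum_k\psi(y-k)=1$. Only $O(N_1)$ facets and ridges belong to a body which is not deep. Applying (7) to their surplus weights, we obtain
$$\sum_{\alpha\ \rm regular}E_\alpha\ge\sum_{\alpha\ \rm deep}\widetilde E_\alpha-o(1)N_1,\tag9$$
where, in a chart at $\alpha$,
$$\widetilde E_\alpha=\frac12\sum_{f\subset\partial Q}\int_fH_f+\frac18\sum_{\rho(c)\subset\partial Q}\int_{\rho(c)}q_c+\mathcal R_\alpha .$$
With sums over the same $f$ and $c$, put
$$\Xi_\alpha=\sum|\xi_f|^2,\qquad\mathcal T_1=\sum T_f,\qquad\mathcal T_2=\sum T_c .$$
Lemma 5 gives
$$\widetilde E_\alpha\ge\tfrac1{200}\,\Xi_\alpha+\tfrac1{16}(\mathcal T_1+\mathcal T_2)+\mathcal R',$$
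where $\mathcal R'$ is a small term.

**Cancellation of linear terms.** Let $\xi^{(1)}$ be the collection with all $H_f\equiv1$ and all $S_f^j\equiv0$. Let $\xi^{(2)}$ have all $H_f\equiv0$ and all $S_f^j\equiv1$. By Lemma 5, the values of the linear parts of $\mathcal T_1,\mathcal T_2$ at $\xi^{(1)},\xi^{(2)}$ form a matrix which converges to an invertible diagonal matrix.

We can therefore choose $\lambda_1,\lambda_2=o(1)$ so that the linear part $L$ of the small term $\mathcal R'+\lambda_1\mathcal T_1+\lambda_2\mathcal T_2$ vanishes at $\xi^{(1)}$ and $\xi^{(2)}$. Since $\mathcal T_1,\mathcal T_2\ge0$,
$$\widetilde E_\alpha\ge\tfrac1{200}\,\Xi_\alpha+L(\xi)-o(1)|\xi|^2 .\tag{10}$$
Averaging (10) over the $\mathcal G$-orbit of the chart, we may assume that $L$ is $\mathcal G$-invariant.

Consider any collection in which $\xi_f$ depends only on the direction of $f$. Averaging over $\pm I$ removes the non-constant parts of all $H_f$ and $S_f^j$. Averaging over the permutations then gives a combination of $\xi^{(1)}$ and $\xi^{(2)}$. So $L$ vanishes on every such collection.

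Now sum (10) over the deep bodies. Suppose that all bodies within distance $3Mn$ of an edge $f$ are deep. Up to $\mathcal G$, their charts are translates of one another. The total contribution of $\xi_f$ to $\sum L$ is thus the value of $L$ on the collection equal to $\xi_f$ on all edges parallel to $f$, and to $0$ on the others. This value is zero.

The remaining $O(N_1)$ edges contribute $o(1)N_1$. Also $\sum|\xi|^2=O(\sum\Xi_\alpha+N_1)$. Together with (8) and (9), this gives, for large $p$,
$$\sum_\alpha E_\alpha\ge\frac\theta2N_1+\frac1{400}\sum_{\alpha\ \rm deep}\Xi_\alpha\ge0 .$$
If equality holds, then $N_1=0$, every body is deep, and every $\xi_f$ vanishes. The packing is then an isometric image of $\Lambda_{n,p}+K$. ∎

## 6. Proof of Theorem 2

Put
$$\tau=8\varepsilon\log p,\qquad\gamma=n^3\varepsilon\log^3p .$$
In this section, implied constants are absolute. The symbol $o(1)$ denotes a quantity tending to $0$ as $C\to\infty$, uniformly in $n\ge2$ and $p\ge C(n\log n)^3$. In particular, $\gamma=o(1)$.

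Let $\Lambda$ be admissible with $\det\Lambda\le D$. We show that $\Lambda=\Lambda_{n,p}$ up to signs of the coordinates. Since $(1-\tau)^p\le p^{-8}$,
$$0\ne z\in\Lambda,\quad|z_l|\le1-\tau\ \text{ for all } l\ne j\quad\Longrightarrow\quad|z_j|\ge1-p^{-7}.\tag{11}$$
So a box with sides parallel to the axes and of length at most $1-\tau$ embeds in $\mathbb R^n/\Lambda$.

The *core* of $v\in\Lambda$ is $v+(1-2\tau)Q$. The cores are disjoint. Let $\mathcal N$ be the set of points outside all cores. It meets each box as above in volume at most $1-(1-2\tau)^n\le2n\tau$.

### 6.1. Counting overlaps

For $i\ne j$, let $Z_{ij}$ be the set of $z\in\Lambda$ such that $z_i$ and $|z_j|$ lie in $(1-\tau,\,1-2p^{-4}]$ and the *shadow*
$$\Pi_z=\{(w_l)_{l\ne i,j}:\ |w_l|\le\tfrac12-\tau,\ |w_l-z_l|\le\tfrac12-\tau\}$$
is non-empty. Put $X_z=p(1-z_i)$ and $Y_z=p(1-|z_j|)$. Admissibility gives $e^{-X_z}+e^{-Y_z}\ge1-p^{-7}$. Applying Lemma 2 to $X_z-2p^{-7}$ and $Y_z-2p^{-7}$, we get
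$$X_zY_z\le\kappa_1:=\kappa^2+p^{-6}.$$

Let $Q^\circ$ consist of the points of $Q$ with at most two coordinates exceeding $\frac12-\tau$ in absolute value, and with none exceeding $\frac12-p^{-4}$. Its volume is $1-O(n^3\tau^3)$.

Suppose $y\in Q^\circ\cap(z+Q^\circ)$ with $0\ne z\in\Lambda$. Then $\|z\|_\infty\le1-2p^{-4}$. By (11), there are two indices $i,j$ with $|z_i|,|z_j|>1-\tau$. At these indices, the coordinates of both $y$ and $y-z$ exceed $\frac12-\tau$ in absolute value. Hence $z$ or $-z$ lies in $Z_{ij}$, and the intersection has volume at most $\varepsilon^2X_zY_z|\Pi_z|$. Inclusion–exclusion in $\mathbb R^n/\Lambda$ gives
$$\det\Lambda\ge1-O(n^3\tau^3)-\frac{\varepsilon^2}2\sum_{i\ne j}\sum_{z\in Z_{ij}}X_zY_z|\Pi_z|.\tag{12}$$

By (11), distinct $z,z'\in Z_{ij}$ with $z_jz_j'>0$ have disjoint shadows. Suppose instead that $z_j>0>z_j'$ and $w\in\Pi_z\cap\Pi_{z'}$. Consider a point $y$ with $|y_i-1|\le\frac14$, $|y_j|\le\frac14$, and remaining coordinates $w$. If $y$ lay in the core of $v$, then (11) would give
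$$z_j-v_j\ge1-p^{-7},\qquad v_j-z_j'\ge1-p^{-7}.$$
This contradicts $z_j-z_j'\le2-4p^{-4}$. So $y\in\mathcal N$, and the doubly covered set of $w$ has volume at most $8n\tau$. Writing $U_{ij}=\bigcup_{z\in Z_{ij}}\Pi_z$, we have
$$\sum_{z\in Z_{ij}}|\Pi_z|\le|U_{ij}|+8n\tau .$$

Comparing (12) with $\det\Lambda\le D$ and (1), we obtain
$$\sum_{i\ne j}\Big(\kappa_1(1-|U_{ij}|)+\sum_{z\in Z_{ij}}(\kappa_1-X_zY_z)|\Pi_z|\Big)=O(\gamma).$$
All terms here are non-negative. Call $z$ *tight* if $X_zY_z\ge\kappa^2-\sqrt\gamma$. By Lemma 2, a tight vector has $X_z,Y_z=\kappa+o(1)$. The unions $U'_{ij}$ of the tight shadows satisfy
$$\sum_{i\ne j}(1-|U'_{ij}|)=O(\sqrt\gamma)=o(1).\tag{13}$$

### 6.2. A basis close to $B$

Fix $i$ and consider the box
$$R=\{y:\ 0.5\le y_i\le0.6,\ \ |y_l|\le\tfrac12-\tau\ \text{ for } l\ne i\}.$$
Its volume is $0.1-o(1)$. For $j\ne i$, let $\ell_j(y)$ be the length of the part of $\mathcal N\cap R$ on the line through $y$ parallel to $e_j$. The mean of $\sum_j\ell_j$ over $R$ is $O(n^2\tau)$. By this and (13), there is $y\in R$ such that:

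* $y$ lies in the core of some $v\in\Lambda$;
* $\sum_{j\ne i}\ell_j(y)=O(n^2\tau)$;
* for every $j\ne i$, the point $y$ projects into the shadow of some $z\in Z_{ij}$.

Fix $j$ and such a $z$, say with $z_j>0$. Suppose that the core of $v'$ meets the segment of $R$ through $y$ parallel to $e_j$. Then $|v_j'|\le1-2\tau$, and (11) applied to $z-v'$ gives $v_j'<0$. Two such vectors $v'$ differ by at most $1-2\tau$ in every coordinate, so they coincide. Thus only the core of $v$ meets the segment, and $\ell_j(y)=|v_j|$.

Finally, $0<v_i\le1.1$, so (11) gives $v_i\ge1-p^{-7}$.

Let $A$ be the matrix whose $i$-th column is this vector $v$, and put $r_l=\sum_{k\ne l}|A_{lk}|$. We have shown that
$$1-p^{-7}\le A_{ii}\le1.1,\qquad\sum_lr_l=O(n^3\tau)=o(1).$$
So $A-I$ has operator norm at most $\frac15$ on $\ell_1$, $\ell_\infty$ and $\ell_2$. Modulo $A\mathbb Z^n$, every vector of $\Lambda$ is congruent to one of sup-norm at most $0.6$, which must be zero. Hence $\Lambda=A\mathbb Z^n$.

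Let $z=Au\in Z_{ij}$. Then $u\in\{0,\pm1\}^n$, $u_i=1$ and $u_j\ne0$. If $u_l\ne0$ for a third index $l$, then $\Pi_z\subset\{|w_l|\ge\frac12-r_l\}$. All such shadows together cover volume $o(1)$. By (13), for each $i<j$ there is therefore a tight vector $A(e_i-\chi_{ij}e_j)$, where $\chi_{ij}=\chi_{ji}=\pm1$. With $h_i=A_{ii}-1$, its two large coordinates give
$$\chi_{ij}A_{ij}=h_i+(\kappa+o(1))\varepsilon\qquad(i\ne j).$$

In particular, $n|h_i|=o(1)$. From now on $\|\cdot\|$ is the Frobenius norm. We have
$$0\ge\log\det A\ge\sum_ih_i-\|A-I\|^2\ge\frac12\sum_i|h_i|-O(n^2\varepsilon^2).$$
So $h_i=o(\varepsilon)$. Admissibility now excludes the second alternative of Lemma 3. After changing signs of coordinates and of basis vectors,
$$A=B+\varepsilon V,\qquad\max_{i,j}|V_{ij}|=o(1).$$

### 6.3. The exact inequality

Put $\beta=(B_{12}/B_{11})^{p-1}$, which is exponentially small. The conditions $\|Ae_i\|_p\ge1$ and $\|A(e_i-e_j)\|_p\ge1$ imply that the following numbers are non-negative:
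$$t_i=V_{ii}+\beta\sum_{l\ne i}V_{li}+p^{-4}\|V\|^2,$$
$$t_{ij}=V_{ii}+V_{jj}-V_{ij}-V_{ji}+0.6\,(V_{ij}^2+V_{ji}^2)+4(V_{ii}^2+V_{jj}^2)+p^{-4}\|V\|^2 .$$

For $t_i$, apply Taylor's formula to $A_{ii}\ge(1-\sum_{l\ne i}A_{li}^p)^{1/p}$. The Hessian of the right-hand side is exponentially small. For $t_{ij}$, put $x=2^\varepsilon(V_{ii}-V_{ij})$ and $x'=2^\varepsilon(V_{jj}-V_{ji})$. The condition gives $e^x+e^{x'}\ge2-p^{-5}\|V\|^2$. Now use $e^x=1+x+(\frac12+o(1))x^2$ and $(V_{ii}-V_{ij})^2\le7V_{ii}^2+\frac76V_{ij}^2$.

Since $B^{-1}=2^\varepsilon\big(I-\frac{\varsigma}{1+n\varsigma}J\big)$, comparison of coefficients gives
$$\operatorname{tr}(B^{-1}V)=\lambda_1\sum_i\Big(V_{ii}+\beta\sum_{l\ne i}V_{li}\Big)+\lambda_2\sum_{i<j}(V_{ii}+V_{jj}-V_{ij}-V_{ji}),$$
with $\lambda_1=1+o(1)$ and $p\lambda_2=\kappa+o(1)$. Moreover,
$$p^2\log\frac{\det A}D=p\operatorname{tr}(B^{-1}V)-\tfrac12\operatorname{tr}V^2+O(n\varepsilon)\|V\|^2 .$$
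Substitute $-2V_{ij}V_{ji}=V_{ij}^2+V_{ji}^2-(V_{ij}+V_{ji})^2$. This yields
$$\begin{aligned}p^2\log\frac{\det A}D\ \ge\ &\frac p2\sum_it_i+\frac12\sum_{i<j}t_{ij}+\Big(\frac12-0.6\kappa-o(1)\Big)\|V\|^2\\&-O(n)\sum_iV_{ii}^2-\frac12\sum_{i<j}(V_{ij}+V_{ji})^2 .\end{aligned}$$

The definitions of $t_i$ and $t_{ij}$ give
$$V_{ii}^2=O(t_i^2+p^{-6}\|V\|^2),$$
$$(V_{ij}+V_{ji})^2=O(t_{ij}^2+t_i^2+t_j^2+p^{-6}\|V\|^2)+o(1)(V_{ij}^2+V_{ji}^2).$$
As $0\le t_i,t_{ij}\le o(1)$ and $n=o(p)$, the two negative sums are absorbed by the positive terms. Since $\frac12-0.6\kappa>0.08$, we arrive at
$$0\ge p^2\log\frac{\det A}D\ge\frac1{20}\|V\|^2 .$$
Thus $V=0$ and $\Lambda=\Lambda_{n,p}$.

Together with Lemma 1, this proves $\Delta(\mathcal B_p^n)=D$ and identifies the critical lattices. Finally, $\Lambda_{n,p}$ contains $2^{-\varepsilon}(e_i-e_j)$ but not $2^{-\varepsilon}(e_i+e_j)$. So the only sign changes preserving it are $\pm I$, and there are exactly $2^{n-1}$ critical lattices. ∎
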